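\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.3in,8.5in},centering]{geometry}

\numberwithin{equation}{section}
\newtheorem*{main}{Main result}
\newtheorem{mainthm}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Hyperbolicity and uniform exponential convergence]{Hyperbolicity of minimizers and viscosity-independent exponential convergence for random Hamilton-Jacobi equations}
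\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R60, 37H15, 37D25, 37L55, 35F21}

\begin{abstract}
We consider Hamilton-Jacobi equations on $\T^d$, in any dimension, forced by white noise or by random kicks. We prove that the global minimizer is almost surely hyperbolic and that the stationary inviscid solutions are smooth near it. We also prove that solutions converge to each other exponentially fast, with a rate and a prefactor independent of the viscosity $\nu\in[0,1]$. For $d>1$, hyperbolicity was known only for kicks, by work of Khanin and Zhang, under assumptions on the distribution of the kicks which we remove. For white noise, a single generic potential driven by one Brownian motion is enough.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the randomly forced Burgers equation
\[
 \partial_t v+(v\cdot\nabla)v=\nu\Delta v-\nabla F(x)\cdot\dot W(t),\qquad x\in\T^d=\R^d/\Z^d,\quad 0\le\nu\le1.
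\]
Here $F=(F_1,\dots,F_M)$ is a smooth map from $\T^d$ to $\R^M$, and $\dot W$ is either a white noise or a sequence of independent kicks. For potential solutions $v=b+\nabla\psi$, with $b\in\R^d$ fixed, it becomes the Hamilton-Jacobi equation
\begin{equation}\label{eq:hj}
 \partial_t\psi+\tfrac12|\nabla\psi+b|^2+F(x)\cdot\dot W(t)=\nu\Delta\psi .
\end{equation}
Under mild conditions this equation has a unique stationary solution, up to additive constants. This is due to Sinai \cite{Sin91} for $\nu>0$, to E, Khanin, Mazel and Sinai \cite{EKMS00} for $\nu=0$ and $d=1$, and to Iturriaga and Khanin \cite{IK03} for $\nu=0$ and all $d$; see also \cite{GIKP05}. For $\nu=0$ the solutions are described by action minimizing curves, and for nondegenerate $F$ exactly one curve minimizes the action on the whole time axis \cite{IK03}. Three finer properties are expected.
\begin{enumerate}
\item[P1.] This global minimizer is hyperbolic.
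\item[P2.] Near it, the stationary inviscid solution is smooth, and the graph of its velocity is the local unstable manifold.
\item[P3.] Solutions approach the stationary one at an exponential rate which does not depend on $\nu$.
\end{enumerate}

For $d=1$, P1 and P2 were proved in \cite{EKMS00}, and the argument was simplified by Boritchev and Khanin \cite{BK13}. Khanin and Zhang \cite{KZ17} proved P1 and P2 in all dimensions for kicks. They assume that $F$ is an embedding, and they restrict both the support and the density of the kicks. The white noise case was left for later work, and we know of no proof of it for $d>1$.

Property P3 was conjectured in \cite[Section 4]{GIKP05}; see the discussion in \cite{Bor18} and the question raised in \cite{IKZ20}. For $\nu=0$, exponential convergence was proved by Boritchev \cite{Bor18} for $d=1$, and by Iturriaga, Khanin and Zhang \cite{IKZ20}, almost surely, in the kicked setting of \cite{KZ17}. Khanin, Zhang and Zhang \cite{KZZ21} obtained a rate uniform in $\nu$ for a nonrandom periodic kick. For random forcing, the best uniform bounds that we know of are polynomial in time \cite{Bor16,Bor18}, even for $d=1$.

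Informally, we prove the following (the precise statements are Main Theorems \ref{thm:conv}--\ref{thm:smooth}).

\begin{main}
Let $F$ be an embedding. Then P1, P2 and P3 hold in every dimension, for white noise and for any kicks with a nonsingular distribution and a finite moment of some positive order. For white noise they also hold for an open dense set of $F$, for every $M\ge1$.
\end{main}

An embedding requires $M>d$, whereas the last statement allows $M=1$.

As in \cite{IK03,KZ17}, we use the concavity of the minimal action as a function of the noise. The main new step is to use it at many times simultaneously. The Monge--Amp\`ere measure of the minimal action controls a determinant of the second variation. A lemma on block Jacobi matrices, in the spirit of the Thouless formula, turns this into exponential growth of Jacobi fields with exponentially small probability of failure. The inviscid estimate then follows by repeatedly improving the error. The idea of such an improvement comes from \cite{IKZ20}; we carry it out with stopping times, which gives a bound in expectation. For $\nu>0$, the mean path of the associated polymer is almost a Jacobi field. This brings the error below $\nu^{1+c}$ in time $O(\log(1/\nu))$, and from then on the Markov mechanism contracts at a uniform rate. A passage from the dynamical to the Markov mechanism is also the strategy of \cite{KZZ21}, where it is implemented differently.

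Section \ref{sec:main} contains the statements. In Section \ref{sec:visc} we collect a priori estimates and state four propositions on the variational problem. Section \ref{sec:inviscid} proves inviscid convergence, Section \ref{sec:hyp} proves P1 and P2, and Section \ref{sec:viscous} proves P3. The four propositions are proved in Sections \ref{sec:cells}--\ref{sec:det}.

\section{Formulation of the main results}\label{sec:main}

Fix $b\in\R^d$ and $F\in C^\infty(\T^d,\R^M)$. We consider two kinds of noise.
\begin{itemize}
\item[(W)] $W$ is a standard two-sided Brownian motion in $\R^M$.
\item[(K)] $W(t)-W(s)=\sum_{s\le j<t}\xi_j$, where the $\xi_j\in\R^M$, $j\in\Z$, are i.i.d. Their law has a nonzero absolutely continuous part, and $\E|\xi_0|^\alpha<\infty$ for some $\alpha>0$.
\end{itemize}
We also consider two conditions on the potentials.
\begin{itemize}
\item[(E)] $F$ is an embedding.
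\item[(G)] $F_1$ has a unique point of maximum $z_+$ and a unique point of minimum $z_-$. There is a unique shortest vector $\sigma$ from $z_+$ to $z_-$. If $DF(z_++t\sigma)(u+tu')=0$ for all $t\in[0,1]$, then $u=u'=0$.
\end{itemize}
\emph{Throughout the paper we assume either \textup{(E)} with \textup{(W)} or \textup{(K)}, or \textup{(G)} with \textup{(W)}.} By Lemma \ref{lem:generic}, (G) holds on an open dense set of $F$ for all $d,M\ge1$.

For absolutely continuous $G$, the integral $\int_s^tG\cdot dW$ is defined by integration by parts, so that
\begin{equation}\label{eq:stieltjes}
 \Big|\int_s^tG\cdot dW\Big|\le \osc_{[s,t]}W\,\Big(\sup|G|+\int_s^t|\dot G|\Big).
\end{equation}
In case (K) it equals $\sum_{s\le j<t}G(j)\cdot\xi_j$, and all velocities are taken left-continuous in time. The action of a curve is
\[
 \bA_{s,t}(\gamma)=\int_s^t\big(\tfrac12|\dot\gamma|^2-b\cdot\dot\gamma\big)\,d\tau-\int_s^tF(\gamma)\cdot dW ,
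\]
and $A_{s,t}(y,z)$ is its minimum over curves in $\T^d$ from $y$ to $z$. A \emph{minimizer} on a time interval is a curve which realizes this minimum on every compact subinterval. It is \emph{global} if the interval is $\R$. Minimizers solve $d\dot\gamma=-\nabla F(\gamma)\cdot dW$, which defines a symplectic flow $\Phi_{s,t}$ on $\T^d\times\R^d$.

Let $K^\nu_{s,t}\varphi$ be the solution of \eqref{eq:hj} at time $t$ with datum $\varphi\in C(\T^d)$ at time $s$. For $\nu>0$ this means that $\phi=\psi+F\cdot(W(t)-W(s))$ solves
\begin{equation}\label{eq:gauge}
 \partial_t\phi+\tfrac12|\nabla\phi+B|^2=\nu\Delta\phi+\nu\operatorname{div}B,\qquad B=b-\nabla F\cdot(W(t)-W(s)).
\end{equation}
We use the following standard facts \cite{IK03,GIKP05}. There is a positive kernel $k^\nu_{s,t}$ such that
\[
 K^\nu_{s,t}\varphi(z)=-2\nu\log\int k^\nu_{s,t}(y,z)e^{-\varphi(y)/2\nu}dy,\qquad
 K^0_{s,t}\varphi(z)=\min_y\{\varphi(y)+A_{s,t}(y,z)\},
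\]
and $K^\nu_{s,t}\varphi\to K^0_{s,t}\varphi$ uniformly as $\nu\to0$. The operators are monotone and commute with constants, so they do not increase the oscillation of a difference. Hence
\[
 D^\nu(s,t)=\sup_{\varphi,\varphi'\in C(\T^d)}\osc\big(K^\nu_{s,t}\varphi-K^\nu_{s,t}\varphi'\big)
\]
does not increase when $[s,t]$ is enlarged.

\begin{mainthm}\label{thm:conv}
There are $C,\lambda>0$, depending only on $F$, $b$ and the law of $W$, such that
\[
 \E D^\nu(0,t)\le Ce^{-\lambda t}\qquad\text{for all }t\ge1\text{ and all }\nu\in[0,1].
\]
\end{mainthm}

Thus for each $\nu$ there is a unique stationary solution modulo constants, and it attracts all solutions at this rate. The inequality $\|\nabla u\|_{L^2}^2\le\osc u\,\|\Delta u\|_{L^1}$ and Lemma \ref{lem:sc} give $\E\sup\|v(t)-v'(t)\|_{L^2}\le Ce^{-\lambda t/2}$ for $t\in\N$, where the supremum is over pairs of Burgers velocities $v=b+\nabla K^\nu_{0,t}\varphi$. So the Burgers equation mixes exponentially, uniformly in $\nu$.

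For $\nu=0$, let $\psi^-(\cdot,t)$ and $\psi^+(\cdot,t)$ be the limits, modulo constants, of $A_{-T,t}(0,\cdot)$ and $-A_{t,T}(\cdot,0)$ as $T\to\infty$. These are the backward and forward stationary solutions.

\begin{mainthm}\label{thm:hyp}
Almost surely there is a unique global minimizer $x$. The Lyapunov exponents $\chi_1\le\dots\le\chi_{2d}$ of $D\Phi$ along $(x,\dot x)$ satisfy $\chi_d<0<\chi_{d+1}$.
\end{mainthm}

\begin{mainthm}\label{thm:smooth}
Almost surely $\psi^\pm(\cdot,0)$ are $C^\infty$ near $x(0)$. Near $(x(0),\dot x(0))$, the graphs of $b+\nabla\psi^-(\cdot,0)$ and $b+\nabla\psi^+(\cdot,0)$ are the local unstable and the local stable manifold, respectively.
\end{mainthm}

\begin{remark}
In case (K) we do not need Assumptions 1--3 of \cite{KZ17}, and (K) is weaker than Assumption 5 there. Some hypothesis on the kicks is necessary, since $\xi_j\equiv0$ gives zero exponents. For the homogeneous forcing $F=(\cos2\pi k\cdot x,\sin2\pi k\cdot x)_{k\in\mathcal K}$, condition (E) is sharp. It holds if $\mathcal K$ generates $\Z^d$. Otherwise $F$ is invariant under a nontrivial translation, and the global minimizer is not unique. We do not classify all admissible $F$, optimize the smoothness of $F$, or identify the best $\lambda$.
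\end{remark}

\section{Viscosity solutions and the minimizers}\label{sec:visc}

Positive constants $C,c$ depend only on $F$, $b$ and the law of $W$, and may change from line to line. A function on $\T^d$ is \emph{$\beta$-semi-concave} if its lift minus $\frac\beta2|x|^2$ is concave. It is then $C\beta$-Lipschitz.

\begin{lemma}\label{lem:sc}
For $\nu\in[0,1]$, the function $K^\nu_{s,t}\varphi$ is $C(1+(t-s)^{-1}+\osc_{[s,t]}W)$-semi-concave. So are $A_{s,t}(y,\cdot)$ and $A_{s,t}(\cdot,z)$. If $\varphi$ is $\beta$-semi-concave, then in the bound for $K^\nu_{s,t}\varphi$ one may replace $(t-s)^{-1}$ by $\beta$.
\end{lemma}

\begin{proof}
This is Kruzhkov's argument. By approximation, let $\nu>0$ and let $\varphi$ be smooth. Put $N=1+\osc_{[s,t]}W$, and let $\mu(\tau)$ be the maximum of $\phi_{ee}(\cdot,\tau)$ over $\T^d$ and unit vectors $e$. Then $|\nabla\phi|\le C\mu$. By \eqref{eq:gauge},
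\[
 \partial_t\phi_{ee}+|\nabla\phi_e+B_e|^2+(\nabla\phi+B)\cdot(\nabla\phi_{ee}+B_{ee})=\nu\Delta\phi_{ee}+\nu\operatorname{div}B_{ee}.
\]
At a maximum point this gives $\dot\mu\le-\mu^2/4+CN^2$, and both bounds follow. Next, $A_{s,t}(y,\cdot)=K^0_{s,t}\varphi$ when $\varphi$ is a large multiple of $\dist(\cdot,y)$. Reversing time gives the claim for $A_{s,t}(\cdot,z)$.
\end{proof}

Applied on $[\frac12,1]$, the lemma shows that $\sup_\nu\E D^\nu(0,1)^2<\infty$. With a large constant $C$, put
\[
 \kappa(t)=C\inf_{0<\delta\le1}\big(\delta^{-1}+\osc_{[t-\delta,t+\delta]}W\big),\qquad N_k=2+\osc_{[k-1,k+2]}W .
\]
If $s\le t-1$ and $u\ge t+1$, then $K^\nu_{s,t}\varphi$, $A_{s,t}(y,\cdot)$ and $A_{t,u}(\cdot,z)$ are $\kappa(t)$-semi-concave. If $\gamma$ is a minimizer on $[s,u]$, then $\dot\gamma(t)-b$ is a supergradient of $A_{s,t}(\gamma(s),\cdot)$ at $\gamma(t)$, and $b-\dot\gamma(t)$ is a supergradient of $A_{t,u}(\cdot,\gamma(u))$ there. In particular $|\dot\gamma(t)|\le C\kappa(t)$.

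On $[k,k+1]$ we have $\kappa\le CN_k$. In case (K) we also have $\kappa(t)\le C/\dist(t,\Z)$. Put $\Lambda_k=e^{CN_k^2}$ in case (W) and $\Lambda_k=N_k^C$ in case (K), with $C$ large. Then
\begin{equation}\label{eq:Lambda}
 \sup_{[k,k+1]}\kappa\le\Lambda_k,\qquad \int_k^{k+1}\kappa\le\log\Lambda_k,\qquad \P\big(\Lambda_1\cdots\Lambda_m>e^{Cm}\big)\le e^{-m}.
\end{equation}
The last bound holds because $\E\Lambda_0^c<\infty$ and the sequence has finite range of dependence.

We write $\|h(t)\|=|h(t)|+|\dot h(t)|$. A \emph{Jacobi field} along a minimizer $x$ is a solution of $d\dot J=-D^2F(x)J\cdot dW$.

\begin{lemma}\label{lem:gronwall}
Suppose that $d\dot h=-(\Gamma h+R)\cdot dW$ on $[k,k+1]$, where $|\Gamma|\le C$, $|\dot\Gamma|\le CN_k$ and $|R|+|\dot R|\le\rho$. Then $\|h(t)\|\le\Lambda_k(\|h(s)\|+\rho)$ for $s,t\in[k,k+1]$.
\end{lemma}

\begin{proof}
Case (K) is immediate. In case (W) let $P=\int_k^t\Gamma\cdot dW$ and $S=\int_k^tR\cdot dW$. By \eqref{eq:stieltjes}, $|P|\le CN_k^2$ and $|S|\le CN_k\rho$. The function $u=\dot h+Ph+S$ satisfies $\dot h=u-Ph-S$ and $\dot u=P(u-Ph-S)$. Apply Gronwall's inequality to the pair $(N_k^2h,u)$.
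\end{proof}

The lemma applies with $R=0$ to Jacobi fields. It also applies with $R=0$ to the lifted difference $h=y-x$ of two minimizers, taking $\Gamma=\int_0^1D^2F(x+\theta h)\,d\theta$.

\begin{lemma}\label{lem:switch}
We have
\[
 D^0(s,t)=\max_{y,y',z,z'}\{A_{s,t}(y,z')+A_{s,t}(y',z)-A_{s,t}(y,z)-A_{s,t}(y',z')\}.
\]
Suppose that any two minimizers on $[s,t]$ are $\delta$-close at some time $\tau\in[s+1,t-1]$ with $\kappa(\tau)\le C$. Then $D^0(s,t)\le C\delta$.
\end{lemma}

\begin{proof}
For ``$\ge$'', recall that $A_{s,t}(y,\cdot)$ is a solution. For ``$\le$'', choose $y$ optimal for $K^0_{s,t}\varphi(z)$ and $y'$ optimal for $K^0_{s,t}\varphi'(z')$. For the last claim, take minimizers from $y$ to $z$ and from $y'$ to $z'$, and exchange their parts after time $\tau$. This costs at most $C\delta$, since $A_{\tau,t}(\cdot,z)$ and $A_{\tau,t}(\cdot,z')$ are $C$-Lipschitz.
\end{proof}

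We now isolate the part of the noise that will be varied. Divide time into \emph{cells} $[5j,5j+5)$. The first proposition says that on some cells, finitely many averages of $F$ determine the position of an almost minimizing curve.

\begin{proposition}\label{prop:cells}
On an enlarged probability space, each cell can be labelled active or inactive so that the labelled cells are i.i.d. and each is active with probability $p_0>0$. There are probability measures $\fm_1,\dots,\fm_l$ on $[0,5)$ such that the following holds, conditionally on $[0,5)$ being active.
\begin{enumerate}
\item We have $\osc_{[0,5]}W\le C$ and $dW=dw+\sum_i\zeta^i\fm_i$ on the cell. The vector $\zeta=(\zeta^i)\in\R^{Ml}$ is independent of $w$, is bounded, and has a bounded density.
\item Put $\Psi(\gamma)=(\int F(\gamma)\,d\fm_i)_{i\le l}$ and $\cE(\gamma)=\bA_{0,5}(\gamma)-A_{0,5}(\gamma(0),\gamma(5))$. For every minimizer $x$ and every curve $y$ on $[0,5]$,
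\begin{equation}\label{eq:obs}
 \dist(y(2),x(2))^2\le C\big(\cE(y)+|\Psi(y)-\Psi(x)|^2\big).
\end{equation}
\end{enumerate}
\end{proposition}

If the cell $[5j,5j+5)$ is active, we call $5j+2$ a \emph{marked time}. Note that $\kappa\le C$ within distance $1$ of a marked time.

Let $L\in5\N$ and let $f,g\in C(\T^d)$ be nonrandom. Let $x$ minimize
\[
 \cA(\gamma)=f(\gamma(0))+\bA_{0,L}(\gamma)+g(\gamma(L)).
\]
Put $f_t=K^0_{0,t}f$, $g_t=\min_z\{A_{t,L}(\cdot,z)+g(z)\}$ and $Q_t=f_t+g_t-\min\cA$. Thus $Q_t(z)$ is the least value of $\cA(y)-\cA(x)$ among curves with $y(t)=z$.

\begin{lemma}\label{lem:touch}
Let $1\le t\le L-1$. Then $0\le Q_t(x(t)+h)\le\kappa(t)|h|^2$ for all $h\in\R^d$. If $\psi$ is $\kappa(t)$-semi-concave and $\osc(\psi-f_t)\le\eps$, then every supergradient $p$ of $\psi$ at $x(t)+h$ satisfies
\[
 |p+b-\dot x(t)|\le C\kappa(t)(|h|+\sqrt\eps).
\]
\end{lemma}

\begin{proof}
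Write $p_*=\dot x(t)-b$. At $x(t)$ the functions $f_t$ and $g_t$ have supergradients $p_*$ and $-p_*$, and their sum is minimal. This gives the first claim, and also
\[
 |\psi(x(t)+u)-\psi(x(t))-p_*\cdot u|\le\tfrac12\kappa(t)|u|^2+\eps\qquad(u\in\R^d).
\]
Use this at $u=h$ and $u=h+\rho e$, where $|e|=1$, together with the supergradient inequality for $p$. We get $\rho\,(p_*-p)\cdot e\le C\kappa(t)(|h|+\rho)^2+2\eps$. Take $\rho=|h|+\sqrt\eps$.
\end{proof}

Let $t_1<\dots<t_n$ be the marked times in $[0,L]$. In the next two propositions, probabilities are conditional on the labels, and the constants do not depend on $L,f,g$.

\begin{proposition}\label{prop:nondeg}
For $k\le n$ and $a>0$, with probability at least $1-Ca$,
\begin{equation}\label{eq:nondeg}
 Q_{t_k}(z)\ge a\dist(z,x(t_k))^2\qquad\text{for all }z\in\T^d.
\end{equation}
In particular, if $n\ge1$ then $x$ is almost surely unique.
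\end{proposition}

\begin{proposition}\label{prop:jacobi}
There is $\lambda_0>0$ with the following property. Let $m\ge C$ and $m+2\le k\le n-m-1$. With probability at least $1-e^{-cm}$, every Jacobi field along $x$ satisfies
\begin{gather}
 \|J(t_k)\|\le e^{-\lambda_0m}\big(|J(t_{k-m})|+|J(t_{k+m})|\big),\label{eq:H1}\\
 |\dot J(t_{k+m})|\le e^{-\lambda_0m}|J(t_{k-m})|\qquad\text{if }J(t_{k+m})=0.\label{eq:H2}
\end{gather}
\end{proposition}

The last proposition replaces the assumptions on the support made in \cite{IK03,KZ17}.

\begin{proposition}\label{prop:start}
For every $q>0$ there is $T\in\N$ with $\P(D^0(0,T)\le q)>0$.
\end{proposition}

\section{Exponential convergence in the inviscid case}\label{sec:inviscid}

\begin{proposition}\label{prop:upgrade}
There are $C_0,\varrho>0$ such that the following holds for all small $q$, with $L=L(q)=5\lceil C_0\log(1/q)\rceil$. Let $s<0$ and $t>L$ be integers. Fix the noise outside $[0,L)$, and suppose that $D^0(s,0)\le q$ and $D^0(L,t)\le q$. Then $D^0(s,t)\le q^3$ with probability at least $1-q^\varrho$.
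\end{proposition}

\begin{proof}
Take $f=A_{s,0}(0,\cdot)$ and $g=A_{L,t}(\cdot,0)$. Let $m=\lfloor\theta\log(1/q)\rfloor$ and $j=\lceil4/(\lambda_0\theta)\rceil$, where $\theta$ is a small constant fixed below. Choose $C_0$ large in terms of $\theta$. Outside an event of probability $q^\varrho$, where $\varrho=\varrho(\theta)>0$, we have:
\begin{itemize}
\item $n\ge2jm+4$, and \eqref{eq:nondeg} holds with $a=q^{1/4}$ for all $k\le n$;
\item \eqref{eq:H1} holds for all $k\in[m+2,n-m-1]$;
\item for these $k$, the product of the $\Lambda_i$ over $t_{k-m}\le i<t_{k+m}$ is at most $e^{Cm}$.
\end{itemize}
This follows from Propositions \ref{prop:nondeg} and \ref{prop:jacobi}, from \eqref{eq:Lambda}, and from large deviation bounds for the labels. The union bounds involve only $O(\log(1/q))$ indices.

Let $y$ be any minimizer on $[s,t]$, and put $\sigma_k=\dist(y(t_k),x(t_k))+|\dot y(t_k)-\dot x(t_k)|$. By Lemma \ref{lem:switch}, both $A_{s,0}(y(s),\cdot)-f$ and $A_{L,t}(\cdot,y(t))-g$ have oscillation at most $q$. Hence $\cA(y)\le\cA(x)+2q$. Now \eqref{eq:nondeg} and Lemma \ref{lem:touch}, applied to $A_{s,t_k}(y(s),\cdot)$, give $\sigma_k\le Cq^{3/8}$ for all $k$.

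Fix $k\in[m+2,n-m-1]$, and lift $h=y-x$ so that $\|h(t_k)\|=\sigma_k$. By Lemma \ref{lem:gronwall}, $\|h\|\le e^{Cm}\sigma_k$ on $[t_{k-m},t_{k+m}]$. Moreover $h$ solves the Jacobi equation with the remainder
\[
 R=\nabla F(x+h)-\nabla F(x)-D^2F(x)h,\qquad |R|+|\dot R|\le C\kappa\|h\|^2 .
\]
Let $J$ be the Jacobi field with the same data as $h$ at $t_k$. Applying Lemma \ref{lem:gronwall} to $h-J$, we get $\|h\|/\sigma_k\le e^{C_1m}$ and $\|h-J\|\le e^{C_1m}\sigma_k^2$ on this interval, with $C_1$ independent of $\theta$. (If $\sigma_k=0$ there is nothing to prove.) Fix $\theta$ so that $e^{C_1m}\le q^{-1/10}$. Then $|h|<1/2$, so $|h(t_{k\pm m})|\le\sigma_{k\pm m}$. By \eqref{eq:H1},
\[
 \sigma_k\le e^{-\lambda_0m}\big(\sigma_{k-m}+\sigma_{k+m}+2e^{C_1m}\sigma_k^2\big),
 \quad\text{hence}\quad \sigma_k\le4e^{-\lambda_0m}\max(\sigma_{k-m},\sigma_{k+m}).
\]
Iterating $j$ times from $k=\lfloor n/2\rfloor$ gives $\sigma_k\le Cq^4$ for this $k$ and every $y$. Lemma \ref{lem:switch} finishes the proof.
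\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thm:conv} for $\nu=0$]
Fix $q_0$ so small that Proposition \ref{prop:upgrade} applies to all $q\le q_0$ and $q_0^{\varrho/12}\le1/2$. Define
\[
 q_{j+1}=q_j^3,\qquad \tau_j=\min\{t\in\N: D^0(0,t)\le q_j\}.
\]
The $\tau_j$ are stopping times. We claim that for some $\mu>0$,
\begin{equation}\label{eq:moment}
 \E e^{\mu\tau_j}\le q_j^{-\varrho/6}\qquad\text{for all }j\ge0.
\end{equation}
By Proposition \ref{prop:start} and independence, $\tau_0$ has an exponential tail. So \eqref{eq:moment} holds for $j=0$ if $\mu$ is small. We also require that $\mu L(q)\le\frac\varrho{12}\log(1/q)$ for $q\le q_0$.

Assume \eqref{eq:moment} for $j$. A \emph{trial} consists of three consecutive time intervals. The first lasts until its $D^0$ is at most $q_j$. The second has length $L(q_j)$. The third again lasts until its own $D^0$ is at most $q_j$. The noises on the three intervals are independent, so the duration $\Theta$ of the trial satisfies
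\[
 X:=\E e^{\mu\Theta}\le q_j^{-5\varrho/12}.
\]
The trial succeeds if $D^0\le q_{j+1}$ on the union of the three intervals. Given the first and the third, it fails with probability at most $q_j^\varrho$, by Proposition \ref{prop:upgrade}. Therefore $\E[e^{\mu\Theta};\text{failure}]\le q_j^\varrho X\le1/2$. Successive trials are i.i.d., and by monotonicity $\tau_{j+1}$ is at most the time at which the first successful trial ends. Hence
\[
 \E e^{\mu\tau_{j+1}}\le\sum_{i\ge0}2^{-i}X\le q_j^{-\varrho/2}=q_{j+1}^{-\varrho/6},
\]
which proves the claim.

For large $t$, take the largest $j$ with $q_j^{-\varrho/6}\le e^{\mu t/2}$. Then $q_j\le e^{-\mu t/\varrho}$, and \eqref{eq:moment} gives $\P(D^0(0,t)>q_j)\le e^{-\mu t/2}$. On the exceptional event we use $D^0(0,t)\le D^0(0,1)$ and the Cauchy--Schwarz inequality.
\end{proof}

\section{Nonzero Lyapunov exponents and local smoothness}\label{sec:hyp}

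By Section \ref{sec:inviscid} and the Borel--Cantelli lemma, almost surely $D^0(-T,0)$ and $D^0(0,T)$ are at most $e^{-cT}$ for large $T$. Thus $\psi^\pm$ exist, and any base point may be used in their definition.

\begin{proof}[Proof of Main Theorem~\ref{thm:hyp}]
Global minimizers exist by compactness. Take $f=\psi^-(\cdot,0)$ and $g=-\psi^+(\cdot,L)$. These functions are independent of the labelled noise in $[0,L)$, so we may condition on them. A global minimizer $y$ minimizes
\[
 A_{-T,0}(y(-T),\gamma(0))+\bA_{0,L}(\gamma)+A_{L,T}(\gamma(L),y(T))
\]
for every large $T$, and therefore it minimizes $\cA$. By Proposition \ref{prop:nondeg} with $L\to\infty$, the global minimizer is unique. We denote it by $x$.

The exponents exist by Oseledets' theorem, since $\E\log\Lambda_0<\infty$. Let $t_1<t_2<\cdots$ be the positive marked times. Use \eqref{eq:H2} with $k=m+2$ and $L$ large. With probability at least $1-e^{-cm}$, the inverse of $D\Phi_{t_2,t_{2m+2}}$ expands the $d$-dimensional space of vertical vectors by $e^{\lambda_0m}$. A symplectic matrix and its inverse have the same singular values. So the $d$-th largest singular value of $D\Phi_{t_2,t_{2m+2}}$ is at least $e^{\lambda_0m}$. Since $t_{2m+2}/m\to10/p_0$ almost surely, we obtain $-\chi_d=\chi_{d+1}\ge\lambda_0p_0/10$.
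\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thm:smooth}]
We treat $\psi^-$; the proof for $\psi^+$ is the same with time reversed. Write $X_k=(x(k),\dot x(k))$.

We use the stable manifold theorem in the following form \cite[Theorem 5.1 and \S5.3]{Rue79}. Suppose that for every $r$, the logarithm of the $C^r$ norm of $\Phi_{-1,0}^{-1}$ on the unit ball around $X_0$ is integrable, and let $0<\lambda'<\chi_{d+1}$. Then almost surely there are $\beta>\alpha>0$ such that
\[
 \cW^u=\big\{X:\ |X-X_0|<\alpha,\ \ |\Phi_{-k,0}^{-1}X-X_{-k}|\le\beta e^{-\lambda'k}\text{ for all }k\ge0\big\}
\]
is a $d$-dimensional $C^\infty$ submanifold, the local unstable manifold. The hypothesis is clear in case (K). In case (W), write the flow in the variables $(\gamma,\dot\gamma+\nabla F(\gamma)\cdot W)$. Gronwall's inequality bounds the speeds by $e^{CN_{-1}}$, and then the logarithm of the $C^r$ norm by $C_re^{CN_{-1}}$, which is integrable.

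Let $Q_t=\psi^-(\cdot,t)-\psi^+(\cdot,t)$, normalized to have minimum $0$. Apply Proposition \ref{prop:nondeg} to each cell. By the Borel--Cantelli lemma, $Q_t\ge t^{-2}\dist(\cdot,x(t))^2$ at all marked times with $|t|$ large.

By compactness, each point of $\T^d$ is the endpoint of a minimizer $y$ on $(-\infty,0]$. As in the previous proof, for $t\le0$ the vector $\dot y(t)-b$ is a supergradient of $\psi^-(\cdot,t)$ at $y(t)$. For $t<0$ the point $y(t)$ minimizes $\psi^-(\cdot,t)+A_{t,0}(\cdot,y(0))$. This function differs from $Q_t$ by a function of oscillation at most $D^0(t,0)$. Hence $Q_t(y(t))\le D^0(t,0)$. With Lemma \ref{lem:touch}, this shows that $(y,\dot y)$ is $e^{-c|t|}$-close to $(x,\dot x)$ at all marked times $t\le-k_0$, where $k_0=k_0(\omega)$ does not depend on $y$. Almost surely, the product of the $\Lambda_i$ between consecutive marked times near $t$ is $e^{o(|t|)}$. So by Lemma \ref{lem:gronwall} the same bound holds at all integers $t\le-k_0$, after changing $c$ and $k_0$.

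Lemma \ref{lem:touch} also gives
\begin{equation}\label{eq:cone}
 |\dot y(0)-\dot x(0)|\le C\kappa(0)\dist(y(0),x(0)).
\end{equation}
Choose $\lambda'<\min(c,\chi_{d+1})$. If $y(0)$ is close enough to $x(0)$, then $(y(0),\dot y(0))\in\cW^u$. Indeed, the required inequalities hold for large $k$ by the exponential bound, and for the remaining finitely many $k$ by \eqref{eq:cone} and continuity.

By \eqref{eq:cone}, the tangent space of $\cW^u$ at $X_0$ projects onto $\R^d$. So near $X_0$ the manifold is the graph of a smooth function. This function equals $b+\nabla\psi^-(\cdot,0)$ wherever the gradient exists near $x(0)$. Since $\psi^-(\cdot,0)$ is Lipschitz, the theorem follows.
\end{proof}

\section{Uniformity in the viscosity}\label{sec:viscous}

Let $\nu>0$. Given a datum $\varphi$ at time $s$, let $\pi_z$ be the probability measure proportional to $k^\nu_{s,t}(y,z)e^{-\varphi(y)/2\nu}dy$. For continuous $\vartheta$,
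\begin{equation}\label{eq:laplace}
 2\nu\log\int e^{\vartheta/2\nu}d\pi_z=K^\nu_{s,t}\varphi(z)-K^\nu_{s,t}(\varphi-\vartheta)(z).
\end{equation}
The first lemma is a form of Birkhoff's contraction \cite{Bir57}.

\begin{lemma}\label{lem:birkhoff}
For $u<s<t$ we have $D^\nu(u,t)\le D^\nu(u,s)\big(1-e^{-D^\nu(s,t)/2\nu}\big)$.
\end{lemma}

\begin{proof}
By \eqref{eq:laplace}, $\pi_z\ge e^{-D^\nu(s,t)/2\nu}\pi_{z'}$ for all $z,z'$. So the Markov operator $\vartheta\mapsto\int\vartheta\,d\pi_z$ contracts oscillations by the stated factor. This operator is the derivative of $K^\nu_{s,t}$ at $\varphi$. Integrate along the segment between two data.
\end{proof}

The rate $\nu\log(1/\nu)$ in the next lemma is due, without noise, to Chaintron and Daudin \cite{CD25}. We include a proof for our setting.

\begin{lemma}\label{lem:compare}
Let $\beta\ge2$, let $\varphi$ be $\beta$-semi-concave, and suppose that $\osc W\le\beta$ on all subintervals of $[s,t]$ of length at most $1$. Then
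\[
 \sup|K^\nu_{s,t}\varphi-K^0_{s,t}\varphi|\le C\nu\big(\beta(t-s)+\log(\beta/\nu)\big).
\]
\end{lemma}

\begin{proof}
Let $\psi$ and $\psi'$ be the solutions with viscosities $\nu$ and $\nu'\in(0,\nu)$. Both are $C\beta$-semi-concave, by Lemma \ref{lem:sc}. With $v'=b+\nabla\psi'$, the difference $u=\psi'-\psi$ solves an equation without noise:
\[
 \partial_tu+v'\cdot\nabla u-\tfrac12|\nabla u|^2=\nu\Delta u-(\nu-\nu')\Delta\psi'.
\]
The maximum principle gives $u\ge-C\nu\beta(t-s)$. For $Z=e^{u/2\nu}$ the equation gives
\[
 \frac d{dt}\int Z=\Big(1-\frac{\nu-\nu'}{2\nu}\Big)\int Z\,\Delta\psi'\le C\beta\int Z .
\]
Since $u$ is $C\beta$-Lipschitz, $\int Z\ge c(\nu/\beta)^d\max Z$. This bounds $u$ from above. Let $\nu'\to0$.
\end{proof}

Lemma \ref{lem:compare} bounds $D^\nu$ only down to a level somewhat above $\nu$, where Lemma \ref{lem:birkhoff} does not yet give a uniform rate. The next proposition crosses this gap.

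\begin{proposition}\label{prop:cross}
For small $\nu$ and $T_\nu=\lceil C\log(1/\nu)\rceil$, we have $\P\big(D^\nu(0,T_\nu)>\nu^{1+c}\big)\le\nu^c$.
\end{proposition}

\begin{proof}
Let $m=\lfloor\theta\log(1/\nu)\rfloor$ and $\eta=\lambda_0\theta/8$, where $\theta$ is a small constant and $\eta\le1/100$. Let $L=5\lceil Cm\rceil$, $S=\lceil C\log(1/\nu)\rceil$ and $T=L+S$. Take $f=A_{-S,0}(0,\cdot)$ and $g=A_{L,T}(\cdot,0)$. By Sections \ref{sec:visc} and \ref{sec:inviscid}, outside an event of probability $\nu^c$ we have:
\begin{itemize}
\item $D^0(-S,0)\le\nu$ and $D^0(L,T)\le\nu$;
\item $N_k\le\nu^{-\eta}$ for $-S-1\le k\le T$, and $\Lambda_0\cdots\Lambda_L\le e^{Cm}$;
\item $n\ge2m+3$, and \eqref{eq:H2} holds between $s=t_2$ and $t=t_{2m+2}$;
\item \eqref{eq:nondeg} holds at $s$ and at $t$ with $a=\nu^\eta$.
\end{itemize}
Fix such a noise. The constants in the factors $e^{Cm}$ below do not depend on $\theta$, so we may choose $\theta$ to make all these factors at most $\nu^{-1/4}$. Put
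\[
 \eps=\nu^{1-2\eta},\qquad r=\nu^{1/2-2\eta},\qquad U=\{z:\dist(z,x(t))\le r\}.
\]
Let $\psi$ be any viscous solution started at time $-S-1$, and let $v=b+\nabla\psi$. By Lemma \ref{lem:compare},
\begin{equation}\label{eq:close}
 \osc(\psi(\cdot,\tau)-f_\tau)\le\eps\qquad(0\le\tau\le L).
\end{equation}

\emph{Step one: localization.} For $\tau\in\{s,t\}$ let $\vartheta_\tau(y)=a\pi^{-2}\sum_i\sin^2\pi(y_i-x_i(\tau))$. Then $ca\dist(\cdot,x(\tau))^2\le\vartheta_\tau\le Q_\tau$. For $\tau<\tau'\le T$, let $\pi_z^{\tau,\tau'}$ be the measure in \eqref{eq:laplace} for the interval $[\tau,\tau']$ and the datum $\psi(\cdot,\tau)$. By Lemma \ref{lem:compare} and \eqref{eq:close},
\begin{equation}\label{eq:loc}
 2\nu\log\int e^{\vartheta_\tau/2\nu}d\pi_z^{\tau,\tau'}\le K^0_{\tau,\tau'}f_\tau(z)-K^0_{\tau,\tau'}(f_\tau-\vartheta_\tau)(z)+C\eps .
\end{equation}

First let $(\tau,\tau')=(t,T)$. We have $\osc(A_{t,T}(\cdot,z)-g_t)\le\nu$ and $\min(Q_t-\vartheta_t)=0$. So the right side of \eqref{eq:loc} is at most $C\eps$. Since $ar^2=\nu^{1-3\eta}$, Chebyshev's inequality gives
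\begin{equation}\label{eq:inU}
 \pi_z^{t,T}(U)\ge1-\nu\qquad\text{for all }z\in\T^d.
\end{equation}

Next let $(\tau,\tau')=(s,t)$ and $z\in U$. We have
\[
 K^0_{s,t}(f_s-\vartheta_s)(z)+g_t(z)\ge\min(f_s-\vartheta_s+g_s)=\min\cA .
\]
So the right side of \eqref{eq:loc} is at most $Q_t(z)+C\eps\le Cr^2$. By Jensen's inequality,
\begin{equation}\label{eq:second}
 \int\dist(y,x(s))^2\,\pi_z^{s,t}(dy)\le C\nu^{1-5\eta}.
\end{equation}

\emph{Step two: the mean path.} Fix $z\in U$. Let $\gamma$ be the diffusion in $\R^d$ which runs backward in time from $\gamma(t)=z$, with generator $\nu\Delta-v\cdot\nabla$. We lift so that $|z-x(t)|\le r$. By the Hopf--Cole transformation, $\gamma(s)$ has law $\pi_z^{s,t}$ modulo $\Z^d$. Write $\langle\cdot\rangle$ for the expectation over $\gamma$. It\^o's formula reads
\begin{equation}\label{eq:ito}
 \frac d{d\tau}\langle G(\gamma(\tau),\tau)\rangle=\langle(\partial_\tau+v\cdot\nabla-\nu\Delta)G\rangle .
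\end{equation}
Let $h=\gamma-x$. By \eqref{eq:close} and Lemma \ref{lem:touch}, $|v(\gamma,\tau)-\dot x|\le C\kappa(\tau)(|h|+\sqrt\eps)$. Apply \eqref{eq:ito} to $|h|^2$, and use Gronwall's inequality with \eqref{eq:Lambda}. We obtain
\begin{equation}\label{eq:crude}
 \langle|h|^2\rangle+\langle|v-\dot x|^2\rangle\le e^{Cm}r^2\qquad\text{on }[s,t].
\end{equation}
Since $|h|=\dist(\gamma,x)$ when $|h|<1/2$, the bounds \eqref{eq:second} and \eqref{eq:crude} show that $\bar h=\langle h\rangle$ satisfies
\begin{equation}\label{eq:mean}
 |\bar h(s)|\le\langle\dist(\gamma(s),x(s))\rangle+2\langle|h(s)|^2\rangle\le C\nu^{1/2-5\eta/2}.
\end{equation}

By \eqref{eq:ito}, $\dot{\bar h}=\langle v\rangle-\dot x$. Apply \eqref{eq:ito} to $v+\nabla F\cdot W$ and to $\nabla F$, and use the gradient of \eqref{eq:gauge}. This gives $d\langle v\rangle=-\langle\nabla F(\gamma)\rangle\cdot dW$. Hence
\[
 d\dot{\bar h}=-(D^2F(x)\bar h+R)\cdot dW,\qquad R=\langle\nabla F(\gamma)-\nabla F(x)-D^2F(x)h\rangle .
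\]
One more application of \eqref{eq:ito} yields
\[
 |R|+|\dot R|\le C\langle\kappa|h|^2+|h||v-\dot x|\rangle+C\nu\le e^{Cm}r^2 .
\]

\emph{Step three: two solutions.} Let $\psi'$ be a second solution, with mean path $\bar h'$ from the same point $z$, and let $u=\psi-\psi'$. At time $t$ the difference $\bar h-\bar h'$ vanishes and has derivative $\nabla u(z,t)$. Let $J$ be the Jacobi field with these data. By Lemma \ref{lem:gronwall} and \eqref{eq:mean},
\[
 |J(s)|\le|\bar h(s)|+|\bar h'(s)|+e^{Cm}r^2\le\nu^{1/2-3\eta}.
\]
Now \eqref{eq:H2} gives $|\nabla u(\cdot,t)|\le C\nu^{8\eta}\nu^{1/2-3\eta}$ on $U$. Hence $\osc_Uu(\cdot,t)\le C\nu^{1+3\eta}$.

Finally, for every $z\in\T^d$,
\[
 \pi_z^{t,T}(U)\,e^{-\psi(z,T)/2\nu}=\int_Uk^\nu_{t,T}(y,z)e^{-\psi(y,t)/2\nu}dy ,
\]
and likewise for $\psi'$. Divide these two identities and use \eqref{eq:inU}. We get $\osc u(\cdot,T)\le\osc_Uu(\cdot,t)+C\nu^2$. Thus $D^\nu(-S-1,T)\le\nu^{1+\eta}$, and the proposition follows by stationarity.
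\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thm:conv} for $\nu>0$]
Let $\nu\le\nu_0$, where $\nu_0$ is small. By Proposition \ref{prop:cross}, $\E[1-e^{-D^\nu(0,T_\nu)/2\nu}]\le\nu^c$. Lemma \ref{lem:birkhoff} and independence give $\E D^\nu(0,1+jT_\nu)\le C\nu^{cj}$ for all $j\in\N$. Since $T_\nu\le C\log(1/\nu)$, this proves the theorem for $t\ge2T_\nu$.

Let $2\le t\le2T_\nu$. Outside an event of probability $\nu^c$ we have $N_k\le\nu^{-1/2}$ for $0\le k\le t$. Then $D^\nu(0,t)\le D^0(1,t)+\nu^{1/3}$ by Lemma \ref{lem:compare}. On the exceptional event we use $D^\nu(0,t)\le D^\nu(0,1)$ and the Cauchy--Schwarz inequality. So $\E D^\nu(0,t)\le Ce^{-ct}+C\nu^c$, and in this range $\nu\le e^{-ct}$. For $t\le2$ the bound is trivial.

For $\nu\in[\nu_0,1]$ we have $D^\nu(0,1)\le C$ with probability at least $1/2$. Hence $\E[1-e^{-D^\nu(0,1)/2\nu}]\le1-c$, and Lemma \ref{lem:birkhoff} on unit intervals finishes the proof.
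\end{proof}

\section{Construction of the active cells}\label{sec:cells}

\begin{proof}[Proof of Proposition~\ref{prop:cells}]
In case (K), write the law of a kick as a mixture in which one component, of positive weight, has bounded support and bounded density. Call $[0,5)$ active if $\xi_2$ is drawn from this component and the other four kicks are bounded by a fixed large constant. Take $l=1$, $\fm_1=\delta_2$ and $\zeta=\xi_2$. Then \eqref{eq:obs} holds because $F$ is bi-Lipschitz.

In case (W), let $I=[2,2+\delta]$ and $\ell_{z,v}(t)=z+(t-2)v$. We first find $\delta\le1$ and a compact set $Z\subset\T^d\times\R^d$ with two properties.
\begin{enumerate}
\item[(i)] The map $(z,v)\mapsto F\circ\ell_{z,v}\in C(I,\R^M)$ is injective on $Z$, and its differential is injective at each point of $Z$.
\item[(ii)] For each neighborhood $U$ of $Z$ there are $\eps_0\in(0,1]$ and a continuous path $w_0$ on $[0,5]$, constant on $I$, with the following property. If $W$ is uniformly close to $w_0$ and $\cE(y)\le\eps_0$, then the pair formed by $y(2)$ and the mean velocity of $y$ on $I$ lies in $U$.
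\end{enumerate}
Under (E), take $\delta=1$, $w_0=0$ and $Z=\T^d\times\{|v|\le C\}$. Property (i) is clear, and (ii) follows from \eqref{eq:stieltjes}.

Under (G), choose $\delta$ so small that $\sigma$ is the unique minimum of $|u|^2/2\delta-b\cdot u$ on $\sigma+\Z^d$. Take $Z=\{(z_+,\sigma/\delta)\}$. Then (i) is the last part of (G).

For (ii), consider first the step function with jumps $Re_1$ at time $2$ and $-Re_1$ at time $2+\delta$. Its action is the free action plus $-RF_1(\gamma(2))+RF_1(\gamma(2+\delta))$. If $\cE(y)\le2\eps_0$, comparison with a curve through $z_+$ and $z_-$ gives
\[
 R\big(F_1(z_+)-F_1(y(2))\big)+R\big(F_1(y(2+\delta))-F_1(z_-)\big)\le C .
\]
So for large $R$ the points $y(2)$ and $y(2+\delta)$ are close to $z_+$ and $z_-$. The displacement of $y$ on $I$ minimizes $|u|^2/2\delta-b\cdot u$ in its class modulo $\Z^d$, up to an error $2\eps_0$. For small $\eps_0$ it is therefore close to $\sigma$. To obtain $w_0$, replace the two jumps by steep linear ramps just outside $I$. For all these noises, curves with $\cE\le1$ have $\int|\dot y|^2\le C(R)$. On such curves, the ramps and a further small uniform perturbation change the action arbitrarily little. This proves (ii).

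Now divide $I$ into $l$ equal intervals, and let $\fm_i$ be the uniform measures on them. As $l\to\infty$, the step functions given by the averages $\Psi(\ell_{z,v})$ converge to $F\circ\ell_{z,v}$, locally in $C^1$ with respect to $(z,v)$. So for large $l$ the map $(z,v)\mapsto\Psi(\ell_{z,v})$ also satisfies (i). Hence this map, and every $C^1$-small perturbation of it, is uniformly bi-Lipschitz on some bounded neighborhood $U'$ of $Z$. Apply (ii) to a neighborhood $U$ whose closure lies in $U'$.

Let $\zeta^i$ be the increments of $W$ on the $l$ intervals, and let $dw=dW-\sum\zeta^i\fm_i$. Then $w$ and the Gaussian vector $\zeta$ are independent. Call the cell active if $|\zeta|<\eps_1$ and $\sup|w-w_0|<\eps_1$, where both paths start at $0$ and $\eps_1$ is small. This event has positive probability, and (1) holds.

It remains to prove \eqref{eq:obs}. We may assume that $\cE(y)\le\eps_0$, since the left side is bounded. Let $y'$ minimize the action on $I$ among lifted curves with the same endpoints as $y|_I$. By \eqref{eq:stieltjes}, both curves have energy at most $C$ on $I$. Since $\osc_IW$ is small, on such curves the second variation in a direction $h$ vanishing at the ends of $I$ is at least $\frac12\int_I|\dot h|^2$. Hence $\sup_I|y-y'|^2\le C\cE(y)$.

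The curves $y'$ and $x$ are orbits on $I$, and their initial conditions lie in $U'$. As $\osc_IW\to0$, the orbit with initial condition $(z,v)$ converges to $\ell_{z,v}$, in $C^1$ with respect to $(z,v)$. Therefore
\[
 \dist(y(2),x(2))\le C|\Psi(y')-\Psi(x)|\le C|\Psi(y)-\Psi(x)|+C\sqrt{\cE(y)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:generic}
Condition \textup{(G)} holds on an open dense subset of $C^\infty(\T^d,\R^M)$.
\end{lemma}

\begin{proof}
On an open dense set, $F_1$ has unique nondegenerate points of maximum and minimum, and no coordinate of $z_--z_+$ equals $1/2$ modulo $1$. There $z_\pm$ and $\sigma$ depend continuously on $F$, so the last condition in (G) is open.

To see that it is dense, fix distinct $s_1,\dots,s_{2d}\in(0,1)$ and consider the linear system $\nabla F_1(z_++s_i\sigma)\cdot(u+s_iu')=0$. Its determinant is a polynomial in the $2d$ gradients. This polynomial is not zero, as one sees by taking the gradient $e_j$ at $s_j$ and at $s_{d+j}$. The gradients can be perturbed independently without moving $z_\pm$.
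\end{proof}

\section{Nondegeneracy of the minimum}\label{sec:nondeg}

Let $\zeta_k,\Psi_k,\cE_k$ refer to the active cell containing $t_k$. Condition on the labels and on all the noise except the $\zeta_k$, which remain independent. The action then has the form $\cA=\cA_0-\sum_k\zeta_k\cdot\Psi_k$. The function $V(\zeta)=-\min\cA$ is defined and convex for all $\zeta$, and its partial derivatives are bounded by $C$. For any curve $y$, replacing it in each active cell by a minimizer shows that
\begin{equation}\label{eq:excess}
 \sum_k\cE_k(y)\le\cA(y)-\cA(x).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:nondeg}]
We follow the maximal function argument in the last section of \cite{KZ17}. Let $e$ be a coordinate direction of $\zeta_k$. On each line parallel to $e$, the second derivative of $V$ is a positive measure of mass at most $C$. By the Hardy--Littlewood inequality, its maximal function exceeds a level $H\ge1$ on a set of length at most $C/H$. Since $\zeta_k$ is bounded and has a bounded density, with probability at least $1-C/H$ we have, for all these directions,
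\[
 V(\zeta+ue)\le V(\zeta)+u\,\partial_eV(\zeta)+Hu^2\qquad(u\in\R).
\]
On the other hand, $V(\zeta+ue)\ge-\cA(y)+u\,e\cdot\Psi_k(y)$ for every curve $y$. Taking $y=x$ gives $\partial_eV=e\cdot\Psi_k(x)$. Optimizing in $u$ then gives
\[
 |\Psi_k(y)-\Psi_k(x)|^2\le CH(\cA(y)-\cA(x)).
\]
With \eqref{eq:obs} and \eqref{eq:excess}, this is \eqref{eq:nondeg} for $a=c/H$. For larger $a$ the statement is empty.

Letting $a\to0$, we see that almost surely all minimizers of $\cA$ agree at $t_1$. By Lemma \ref{lem:touch} they have the same velocity there, so they coincide.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:start}]
The idea is to complete a square, as in the Hubbard--Stratonovich transformation. Let $\zeta^*$ be a Lebesgue density point of the set where the density of $\zeta_k$ is positive, and let $\eta>0$. For small $\eps$, every ball of radius $\eta\eps$ centered within $\eps\sup|\Psi|$ of $\zeta^*$ has positive probability.

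Condition on the first $n$ cells being active, and on their components $w$. Write $\bA_{0,5n}=\bA^0-\sum_k\zeta_k\cdot\Psi_k$. Let $x^*$ minimize
\[
 \bA^0(\gamma)-\sum_k\big(\zeta^*\cdot\Psi_k(\gamma)+\tfrac\eps2|\Psi_k(\gamma)|^2\big)
\]
over all curves on $[0,5n]$. With positive probability, $|\zeta_k-\zeta^*-\eps\Psi_k(x^*)|\le\eta\eps$ for all $k$. Then for any curve $y$, with $\Delta_k=|\Psi_k(y)-\Psi_k(x^*)|$,
\[
 \bA_{0,5n}(y)-\bA_{0,5n}(x^*)\ge\sum_k\big(\tfrac\eps2\Delta_k^2-\eta\eps\Delta_k\big)\ge\eps\sum_k\big(\tfrac14\Delta_k^2-\eta^2\big).
\]
If $y$ is a minimizer, the left side is at most $C$, because $A_{0,5n}$ is $C$-Lipschitz by Lemma \ref{lem:sc}. So $\sum_k\Delta_k^2\le5n\eta^2$ when $n$ is large in terms of $\eps$ and $\eta$. For any two minimizers $y,y'$ there is therefore a $k$ with $|\Psi_k(y)-\Psi_k(y')|\le C\eta$. By \eqref{eq:obs} and Lemma \ref{lem:switch}, $D^0(0,5n)\le C\eta$.
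\end{proof}

\section{A determinant estimate for the second variation}\label{sec:det}

In this section we prove Proposition \ref{prop:jacobi}. The second variation along $x$ is
\[
 \cH(h)=\int|\dot h|^2\,dt-\int D^2F(x)[h,h]\cdot dW .
\]
It is nonnegative on fields which vanish at $0$ and $L$. It is positive on nonzero fields supported in $[t_1,t_n]$, since a null vector would be a Jacobi field vanishing near $0$. So a Jacobi field is determined by its values at two marked times, and these can be prescribed freely.

Let $\cH_k(\alpha,\beta)$ be the second variation on $[t_{k-1},t_k)$ of the Jacobi field with boundary values $\alpha,\beta$. This field minimizes the second variation for these boundary values. Testing with a field that decays linearly to $0$ within unit time from each end gives $\cH_k\le C(|\alpha|^2+|\beta|^2)$. Extending the Jacobi field outward in the same way, and using $\cH\ge0$, gives $\cH_k\ge-C(|\alpha|^2+|\beta|^2)$. Since $\partial_\beta\cH_k=2\dot J(t_k)$, every Jacobi field satisfies
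\begin{equation}\label{eq:velocity}
 |\dot J(t_k)|\le C\big(|J(t_{k-1})|+|J(t_k)|\big).
\end{equation}

Fix $m$ consecutive indices in $\{2,\dots,n-1\}$. Consider the continuous fields which are Jacobi between marked times, vanish at the other marked times, and vanish outside $[t_1,t_n]$. They are parametrized by their values $\mathbf h\in\R^{dm}$ at the chosen times. On them $\cH(h)=\mathbf h\cdot H\mathbf h$, where $H$ is positive definite and block tridiagonal, with bounded $d\times d$ blocks.

\begin{lemma}\label{lem:det}
For $0<\eps\le1$ we have $\E\det(I+\eps H^{-1})\le e^{C\eps m}$.
\end{lemma}

\begin{proof}
Regard $V$ as a function of the $\zeta_k$ in the $m$ chosen cells. By Alexandrov's theorem, almost surely it has a second order expansion at $\zeta$, with a Hessian $\Sigma\ge0$. Let $B\mathbf h$ be the derivative of $(\Psi_k)_k$ at $x$ in the direction $h$. Expand to second order in $\delta$ the inequality
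\[
 V(\zeta+\delta u)\ge-\cA(x+\delta h)+\delta\sum_ku_k\cdot\Psi_k(x+\delta h).
\]
We get $u\cdot\Sigma u\ge2u\cdot B\mathbf h-\mathbf h\cdot H\mathbf h$ for all $u$ and $\mathbf h$. That is, $BH^{-1}B^T\le\Sigma$.

Next apply \eqref{eq:obs} and \eqref{eq:excess} to $y=x+\delta h$, and let $\delta\to0$. This gives $I\le CH+CB^TB$. Therefore
\[
 \det(I+\eps H^{-1})\le(1+C\eps)^{dm}\det(I+C\eps BH^{-1}B^T)\le(1+C\eps)^{dm}\det(I+C\eps\Sigma).
\]

We have $\det(I+C\eps\Sigma)=\sum_S(C\eps)^{|S|}\det\Sigma_S$, where $\Sigma_S$ runs over the principal submatrices. For a convex function, the integral of the determinant of the Alexandrov Hessian is at most the volume of the range of the subdifferential (see \cite[Section 4]{McC97}). Apply this to $V$ as a function of the coordinates in $S$. It gives $\int\det\Sigma_S\,d\zeta_S\le C^{|S|}$. The set $S$ meets at most $|S|$ cells, and in each of them $\zeta_k$ is bounded and has a bounded density. So $\E\det\Sigma_S\le C^{|S|}$. Summing over $S$, we obtain $\E\det(I+C\eps\Sigma)\le(1+C\eps)^{Mlm}$.
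\end{proof}

The next lemma is deterministic.

\begin{lemma}\label{lem:matrix}
Let $C_1,C_2\ge1$ and $\eps=(144\,C_1^2C_2)^{-1}$. Let $H$ be a positive definite block tridiagonal matrix with $m$ diagonal blocks, each of norm at most $C_2$. Suppose that $\det(I+\eps H^{-1})\le e^{C_1\eps m}$. If $(H\mathbf h)_k=0$ for all $k<m$, then
\[
 |h_k|^2\le\frac{C_2+\eps}{\eps}\,e^{-m/(144\,C_1C_2)}\,|h_m|^2\qquad\text{for }k\le2m/3 .
\]
\end{lemma}

\begin{proof}
Write $B_k=H_{k,k+1}$. The pivots of block Gaussian elimination are $P_1=H_{11}$ and $P_{k+1}=H_{k+1,k+1}-B_k^TP_k^{-1}B_k$. They satisfy $0<P_k\le C_2$, and the equations say that $P_kh_k=-B_kh_{k+1}$ for $k<m$. The pivots of $H+\eps I$ are $P_k+Y_k$, where
\[
 Y_1=\eps I,\qquad Y_{k+1}=\eps I+B_k^T\big(P_k^{-1}-(P_k+Y_k)^{-1}\big)B_k .
\]
In particular $\eps\le Y_k\le C_2+\eps$. Let $\mu_k=\|P_k^{-1/2}Y_kP_k^{-1/2}\|$. Then $Y_k\le C_2\mu_k$, and
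\begin{equation}\label{eq:mu}
 \prod_k(1+\mu_k)\le\prod_k\frac{\det(P_k+Y_k)}{\det P_k}=\det(I+\eps H^{-1})\le e^{C_1\eps m}.
\end{equation}
Put $E_k=h_k\cdot Y_kh_k$. The recursion gives
\[
 E_{k+1}=\eps|h_{k+1}|^2+h_k\cdot\big(P_k-P_k(P_k+Y_k)^{-1}P_k\big)h_k\ \ge\ \frac{\eps}{C_2\mu_{k+1}}E_{k+1}+\frac{E_k}{1+\mu_k}.
\]
Hence $E_k\le(1+\mu_k)e^{-\eps/(C_2\mu_{k+1})}E_{k+1}$.

By \eqref{eq:mu}, at most $m/6$ indices have $\log(1+\mu_j)>6C_1\eps$. So for $k\le2m/3$, at least $m/6$ indices $j\in(k,m]$ have $\mu_j\le12C_1\eps$. Multiplying the inequalities, we get
\[
 E_k\le\exp\Big(C_1\eps m-\frac m{72\,C_1C_2}\Big)E_m=e^{-m/(144\,C_1C_2)}E_m.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jacobi}]
Consider the matrix $H$ for the indices $k-m+1,\dots,k+m$, and the one for $k+m-1,\dots,k-m$, listed in this reversed order. Take $C_1=C+1$, with $C$ from Lemma \ref{lem:det}. By Markov's inequality, both matrices satisfy the hypothesis of Lemma \ref{lem:matrix}, with $2m$ in place of $m$, outside an event of probability $2e^{-2\eps m}$.

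Write a Jacobi field as $J=J^u+J^s$, where $J^u(t_{k-m})=0$ and $J^s(t_{k+m})=0$. The values of $J^u$ at marked times solve the equations of Lemma \ref{lem:matrix} for the first matrix, and those of $J^s$ solve them for the second. Therefore
\begin{align*}
 |J^u(t_j)|&\le Ce^{-cm}|J(t_{k+m})|&&\text{for }j=k-1,\ k,\\
 |J^s(t_j)|&\le Ce^{-cm}|J(t_{k-m})|&&\text{for }j=k-1,\ k,\ k+m-1 .
\end{align*}
Together with \eqref{eq:velocity}, these bounds give \eqref{eq:H1} and \eqref{eq:H2} for large $m$.
\end{proof}

\end{document}
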